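\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Convergence to the vortex]{A Liouville theorem and convergence to the vortex for the equivariant Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite energy, equivariant solution to the planar Gross--Pitaevskii equation with nonzero degree converges locally, up to a phase, to the Ginzburg--Landau vortex of that degree. The energy may be arbitrarily large. The proof rests on a virial identity with a nonnegative right hand side, which gives local energy decay and a Liouville theorem.
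\end{abstract}
\maketitle

\section{Introduction}
The Gross--Pitaevskii equation for $n$-equivariant functions on the plane reads
\begin{equation}\label{1.1}
i \partial_{t} u + \partial_{r}^{2} u + \frac{1}{r} \partial_{r} u - \frac{n^{2}}{r^{2}} u + (1 - |u|^{2}) u = 0.
\end{equation}
It is obtained by substituting $\psi(t, x) = u(t, r) e^{i n \theta}$ into
\begin{equation}\label{1.2}
i \partial_{t} \psi + \Delta \psi + (1 - |\psi|^{2}) \psi = 0, \qquad x \in \mathbb{R}^{2}.
\end{equation}
Equation \eqref{1.2} goes back to \cite{Gro} and \cite{Pit}, where it was used to describe quantized vortices in a superfluid. The boundary condition is $|\psi| \to 1$ as $|x| \to \infty$, and $n$ is the degree of $\psi$ at infinity. Since \eqref{1.1} depends only on $n^{2}$, we take $n \geq 1$ throughout.

\begin{remark}
We only study equivariant solutions. Without symmetry, \eqref{1.2} has traveling waves \cite{BSa}, and vortices of degree $n \geq 2$ are not local minimizers of the energy \cite{OS}.
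\end{remark}

\begin{definition}[Ginzburg--Landau vortex]\label{d1}
The vortex of degree $n$ is the static solution $\Psi_{n} = f(r) e^{i n \theta}$, where $f$ is the unique solution to
\begin{equation}\label{1.3}
f'' + \frac{1}{r} f' - \frac{n^{2}}{r^{2}} f + (1 - f^{2}) f = 0, \qquad f(0) = 0, \qquad f(\infty) = 1.
\end{equation}
By \cite{CEQ} and \cite{HH}, $0 < f < 1$ and $f' > 0$ on $(0, \infty)$, the quotient $f / r^{n}$ is a smooth, positive function of $r^{2} \geq 0$, and
\begin{equation}\label{1.4}
1 - f^{2} = O(r^{-2}), \qquad f' = O(r^{-3}), \qquad \text{as} \qquad r \to \infty.
\end{equation}
\end{definition}

The conserved energy for \eqref{1.1} is
\begin{equation}\label{1.5}
E[u] = \int_{0}^{\infty} e \, r dr, \qquad e = f^{2} \Big| \partial_{r} \Big( \frac{u}{f} \Big) \Big|^{2} + \frac{1}{2} (|u|^{2} - f^{2})^{2}.
\end{equation}
By the splitting identity of \cite{LM}, $\pi E[u]$ is the limit as $R \to \infty$ of the difference between the Ginzburg--Landau energies of $\psi$ and of $\Psi_{n}$ on the disc $B_{R}$. We say that $u \in H^{1}_{loc}(0, \infty)$ has finite energy if $E[u] < \infty$. This class contains all equivariant $H^{1}$ perturbations of $\Psi_{n}$, of any size. Such data generate global solutions; see Theorem \ref{t2.1}.

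The basic question is whether the vortex attracts other solutions. For $n = 1$ it is known to be orbitally stable.

\begin{theorem}\label{t1.1}
A solution to \eqref{1.2} whose initial data is sufficiently close to $\Psi_{1}$ in the energy space remains close to $\Psi_{1}$ for all time, up to a translation and a phase.
\end{theorem}
\begin{proof}
See Theorem $2$ of \cite{GPS}. We do not use this result.
\end{proof}

Asymptotic stability is posed as an open problem in \cite{GPS}, and is called long-standing in \cite{LSS}. The linearized equation was studied in \cite{WX}. For $n = 1$ and equivariant perturbations, its spectral theory and dispersive estimates were developed in \cite{CGP} and \cite{LSS}. A zero energy resonance, and the slow decay of sound waves in the plane, make it hard to pass from there to the nonlinear problem. Nonlinear asymptotic stability is known for small perturbations in neighboring settings. These include dark solitons on the line (\cite{BGS}, \cite{GS}, \cite{HM}), radial perturbations of the constant solution in $\mathbb{R}^{3}$ (\cite{GHN}), and the degree one vortex of the abelian Yang--Mills--Higgs model (\cite{LPPSS}).

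Here we settle the equivariant problem for every degree and with no smallness assumption. The main estimate says that the energy spends a time $O(R)$ in the disc of radius $R$.

\begin{theorem}[Local energy decay]\label{t1.2}
For every $n \geq 1$ and $E_{0} < \infty$ there is a constant $C(n, E_{0})$ such that every solution to \eqref{1.1} with $E[u] \leq E_{0}$ satisfies
\begin{equation}\label{1.6}
\int_{\mathbb{R}} \int_{0}^{R} e(t, r) \, r dr dt \leq C(n, E_{0}) \, R \, E[u], \qquad \text{for all} \qquad R \geq 1.
\end{equation}
\end{theorem}

\begin{theorem}[Liouville theorem]\label{t1.3}
Let $u$ be a finite energy solution to \eqref{1.1} such that
\begin{equation}\label{1.7}
\lim_{R \to \infty} \sup_{t \geq 0} \int_{R}^{\infty} e(t, r) \, r dr = 0.
\end{equation}
Then $u = e^{i \vartheta} f$ for a constant $\vartheta \in \mathbb{R}$. In particular, \eqref{1.1} has no other finite energy solution that is periodic in time up to a phase.
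\end{theorem}

\begin{theorem}[Convergence to the vortex]\label{t1.4}
Let $u$ be any finite energy solution to \eqref{1.1}, and let $\psi = u e^{i n \theta}$. There exists $\vartheta \in C^{1}(\mathbb{R}; \mathbb{R})$, with $\frac{d \vartheta}{dt} \in L^{2}(\mathbb{R})$, such that for every $R < \infty$,
\begin{equation}\label{1.8}
\int_{\mathbb{R}} \| e^{-i \vartheta(t)} \psi(t) - \Psi_{n} \|_{H^{1}(B_{R})}^{2} dt < \infty.
\end{equation}
As $t \to \pm \infty$, $e^{-i \vartheta(t)} \psi(t)$ converges to $\Psi_{n}$ weakly in $H^{1}(B_{R})$ for every $R$, and uniformly on compact subsets of $\mathbb{R}^{2} \setminus \{ 0 \}$. Moreover,
\begin{equation}\label{1.9}
\lim_{t \to \pm \infty} \| |\psi(t)|^{2} - |\Psi_{n}|^{2} \|_{L^{p}(\mathbb{R}^{2})} = 0, \qquad 2 < p < \infty.
\end{equation}
\end{theorem}

\begin{remark}
Since $E$ is conserved, convergence cannot hold in the energy norm on the whole plane. Weak convergence is also the notion of asymptotic stability in \cite{BGS} and \cite{GS}. We do not prove that the radiation scatters, and we obtain strong convergence in $H^{1}(B_{R})$ only in the integrated form \eqref{1.8}.
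\end{remark}

The guiding idea comes from Dodson's Liouville theorem \cite{Dod} for the self-dual Chern--Simons--Schr{\"o}dinger equation, which in turn follows \cite{MM}. For that equation, the derivative of the virial $\int \Im(\bar{u} \, r \partial_{r} u)$ is the integral of a square, and the only nonzero functions on which this square vanishes are the Jackiw--Pi vortices. A truncated virial identity can then identify a localized solution without any assumption that it is close to the vortex.

Equation \eqref{1.1} is not self-dual. The derivative of the same virial is formally $2 E[u] + 2 \int (|u|^{2} - f^{2}) r dr$, which has no sign. Our main observation is that the structure used in \cite{Dod} reappears one derivative higher. With $w = u / f$, the derivative of
\begin{equation}\label{1.10}
\int_{0}^{\infty} \Big[ \Im(\partial_{r} \bar{w} \, \partial_{r}^{2} w) + \frac{3}{2} (|u|^{2} - f^{2}) \Im(\bar{w} \, \partial_{r} w) \Big] r^{2} f^{2} dr
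\end{equation}
is a sum of nonnegative terms that vanishes only at the vortex, however large $u$ is. When $f$ is replaced by $1$, the bracket in \eqref{1.10} is one of the conserved densities of the integrable one dimensional equation \cite{ZS}.

After the preliminaries in Section $2$, Theorem \ref{t1.2} is proved in three steps. In Section $3$ we compute the derivative of \eqref{1.10} and prove its positivity from \eqref{1.3}. In Section $4$ we prove an estimate of Morawetz type \cite{Mor} far from the vortex. It controls the errors made in truncating \eqref{1.10}, and so replaces the localization hypothesis of \cite{Dod}. In Section $5$ we combine the two, applying \eqref{1.10} to a time average of the solution, since \eqref{1.10} is not defined on the energy space. Theorems \ref{t1.3} and \ref{t1.4} follow in Section $6$.

For small perturbations in one dimension, the scheme of pairing a virial estimate at a large scale with a second, regularized one was developed in \cite{KMMV}, and was applied to gray solitons in \cite{HM}. See \cite{KM} for virial estimates for small radial solutions to a planar Boussinesq system.

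\section{Finite energy solutions}
A prime denotes $\partial_{r}$. Implicit constants depend only on $n$ and on an upper bound $E_{0}$ for the energy. Fix a smooth function $0 \leq \chi \leq 1$ with $\chi = 1$ on $[0, 1]$ and $\chi = 0$ on $[2, \infty)$, and let $\chi_{R}(r) = \chi(r / R)$. Set
\begin{equation}\label{2.1}
g = f^{2}, \qquad \mu = r g, \qquad \gamma = \frac{r f'}{f}, \qquad k = \frac{\mu'}{\mu} = \frac{1 + 2 \gamma}{r}, \qquad L = \partial_{r}^{2} + k \partial_{r}.
\end{equation}
Write $u = f w$ and $V = |u|^{2} - g = g (|w|^{2} - 1)$. Then $e = g |w'|^{2} + \frac{1}{2} V^{2}$, and by \eqref{1.3}, equation \eqref{1.1} becomes
\begin{equation}\label{2.2}
i \partial_{t} w + L w = N(w), \qquad N(w) = g (|w|^{2} - 1) w.
\end{equation}
Note that
\begin{equation}\label{2.3}
f N(w) = (|u|^{2} - g) u, \qquad N(w)' = \frac{2 \gamma}{r} N(w) + (2 |u|^{2} - g) w' + u^{2} \bar{w}'.
\end{equation}
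Since $\mu \sim r^{2n + 1}$ for $r \leq 1$ and $n \geq 1$, Hardy's inequality gives
\begin{equation}\label{2.4}
\int_{0}^{1} \frac{|w|^{2}}{r^{2}} \mu dr \lesssim \int_{0}^{1} |w'|^{2} \mu dr + |w(1)|^{2}.
\end{equation}

\begin{lemma}\label{l2.1}
If $E[u] \leq E_{0}$, then $|u| \lesssim 1$, $|V| \lesssim r^{-1/2}$, and $\int_{0}^{1} |u|^{2} \frac{dr}{r} \lesssim 1$.
\end{lemma}
\begin{proof}
Let $r \geq 1$. The interval $[r, r + 1]$ contains a point where $V^{2} \leq 2 E_{0} / r$, and the oscillation of $w$ on this interval is $O(r^{-1/2})$. This proves the first two bounds for $r \geq 1$. For $r \leq 1$,
\[
|w(r) - w(1)|^{2} \leq E_{0} \int_{r}^{1} \frac{ds}{\mu(s)} \lesssim r^{-2n},
\]
so $|u| \lesssim 1$. The last bound follows from \eqref{2.4}.
\end{proof}

Let $\mathcal H$ be the space with norm $\| \xi \|_{\mathcal H}^{2} = \int (|\xi|^{2} + |\xi'|^{2}) \mu dr$. The same argument shows that
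\begin{equation}\label{2.5}
\| f \xi \|_{L^{\infty}} + \| \xi / r \|_{L^{2}(\mu)} \lesssim \| \xi \|_{\mathcal H}.
\end{equation}
Hence $\xi \mapsto f \xi e^{i n \theta}$ identifies $\mathcal H$ with the $n$-equivariant functions in $H^{1}(\mathbb{R}^{2})$. The next theorem is the equivariant version of results in \cite{BSm} and \cite{GPS}. We give the proof, since it introduces a regularization that is needed later.

\begin{theorem}\label{t2.1}
If $u_{0} = f w_{0}$ has finite energy, then \eqref{2.2} has a unique solution $w \in w_{0} + C(\mathbb{R}; \mathcal H)$ with $w(0) = w_{0}$. Its energy is conserved.
\end{theorem}
\begin{proof}
Let $H = -L$ be the self-adjoint operator on $L^{2}(\mu)$ with form domain $\mathcal H$. By the Riesz representation theorem there is $\xi_{0}$, with $\| \xi_{0} \|_{L^{2}(\mu)}^{2} \leq E[u_{0}]$, such that $-L w_{0} = H^{1/2} \xi_{0}$ in the dual space $\mathcal H^{\ast}$. The equation for $\xi = w - w_{0}$ is then
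\[
\xi(t) = (e^{-itH} - 1) H^{-1/2} \xi_{0} - i \int_{0}^{t} e^{-i(t - s) H} N(w_{0} + \xi(s)) ds.
\]
By the spectral theorem, the first term lies in $C(\mathbb{R}; \mathcal H)$ and has norm $O(1)$ for $|t| \leq 1$. By \eqref{2.3}, \eqref{2.5}, and Lemma \ref{l2.1}, the map $\xi \mapsto N(w_{0} + \xi)$ is bounded and Lipschitz from any ball of $\mathcal H$ into $\mathcal H$. The constants depend only on $n$, $E_{0}$, and the radius. The contraction principle gives a unique solution, on an interval whose length depends only on $n$ and $E_{0}$.

It remains to prove conservation of energy, which then implies global existence. Fix $\phi \in C_{0}^{\infty}(-1, 1)$ with $\phi \geq 0$ and $\int \phi = 1$. For $0 < \epsilon \leq 1$ let $\phi_{\epsilon}(t) = \epsilon^{-1} \phi(t / \epsilon)$, and define, by convolution in time,
\begin{equation}\label{2.6}
z = \phi_{\epsilon} \ast w, \qquad F = \phi_{\epsilon} \ast N(w) - N(z).
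\end{equation}
Then
\begin{equation}\label{2.7}
i \partial_{t} z + L z = \phi_{\epsilon} \ast N(w) = N(z) + F,
\end{equation}
so $z - w_{0}$ and $Lz$ are smooth functions of $t$ with values in $\mathcal H$. As $\epsilon \to 0$, both $z - w$ and $F$ tend to zero in $\mathcal H$, and $\partial_{t} z$ stays bounded in $\mathcal H^{\ast}$, locally uniformly in $t$. Therefore,
\[
\frac{d}{dt} E[f z] = 2 \Re \int (-L z + N(z)) \partial_{t} \bar{z} \, \mu dr = -2 \Re \int F \partial_{t} \bar{z} \, \mu dr \to 0. \qedhere
\]
\end{proof}

The function $z(t)$ in \eqref{2.6} lies in $H^{3}_{loc}(0, \infty)$ and satisfies $|f z| \lesssim 1$. Also, $\mu z' = \int_{0}^{r} \mu Lz \, ds$ and $\mu$ is increasing, so Hardy's inequality gives
\begin{equation}\label{2.8}
\| z' / r \|_{L^{2}(\mu)} + \| z'' \|_{L^{2}(\mu)} \lesssim \| L z \|_{L^{2}(\mu)} < \infty.
\end{equation}

The energy also controls the variation of a solution in time.

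\begin{lemma}\label{l2.2}
Let $\omega(r)$ be positive and bounded, with $|\omega'| \leq 4 \omega$, and let $E_{\omega}(t) = \int \omega e(t) \, r dr$. For $|s| \leq 2$,
\begin{gather}
\int \omega |u(t + s) - u(t)|^{2} r dr \lesssim |s| E_{\omega}(t) + \Big| \int_{t}^{t + s} E_{\omega}(\tau) d\tau \Big|, \label{2.9} \\
r |u(t + s, r) - u(t, r)|^{2} \lesssim |s|^{1/2}. \label{2.10}
\end{gather}
\end{lemma}
\begin{proof}
Let $\xi = w(t + s) - w(t)$, and let $D(s) = \int \omega |\xi|^{2} \mu dr$ be the left side of \eqref{2.9}. By \eqref{2.2} and Lemma \ref{l2.1},
\[
\aligned
\Big| \frac{dD}{ds} \Big| &\lesssim \int \omega \big[ g (|\xi'| + |\xi|) |w'(t + s)| + f |\xi| |V(t + s)| \big] r dr \\
&\lesssim D(s) + E_{\omega}(t) + E_{\omega}(t + s).
\endaligned
\]
Gronwall's inequality gives \eqref{2.9}. Since $\mu$ is increasing, $\mu |\xi|^{2}(r) \leq 2 \int_{r}^{\infty} |\xi| |\xi'| \mu$. Thus \eqref{2.10} follows from \eqref{2.9} with $\omega = 1$.
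\end{proof}

\section{A virial identity at the vortex}
We now differentiate a truncated version of \eqref{1.10}. With $z$ and $F$ as in \eqref{2.6}, let
\begin{equation}\label{3.1}
W = g (|z|^{2} - 1), \qquad Q = g |z''|^{2} + \frac{g}{r^{2}} |z'|^{2} + W^{2},
\end{equation}
and
\begin{equation}\label{3.2}
I_{R}(t) = \int \chi_{R} \Big[ \Im(\bar{z}' z'') + \frac{3}{2} W \Im(\bar{z} z') \Big] r \mu \, dr.
\end{equation}

\begin{theorem}\label{t3.1}
There exist $c, C > 0$, depending only on $n$ and $E_{0}$, such that for all $R \geq 1$ and $0 < \epsilon \leq 1$,
\begin{equation}\label{3.3}
\aligned
\frac{d}{dt} I_{R} \geq c \int \chi_{R} Q \, r dr &- C \int_{R}^{2R} (Q + g |z'|^{2}) r dr \\
&- C \int_{0}^{2R} (r^{2} |F'|^{2} + r |F| |z'|) \mu dr.
\endaligned
\end{equation}
\end{theorem}

\begin{proof}
We begin with the properties of the vortex that make the identity positive. Let
\begin{equation}\label{3.4}
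y = -\frac{\gamma'}{r}, \qquad G = (1 + \gamma) g,
\end{equation}
and define
\begin{equation}\label{3.5}
\aligned
P_{0} &= 2 \big[ (3 + 2 \gamma) y + G - 1 \big] + \frac{2 (1 + 2 \gamma)}{r^{2}}, \\
P_{+} &= 1 + \frac{1}{2} G + \Big( \gamma - \frac{3}{2} \Big) y, \qquad
P_{-} = P_{+} - \frac{9}{8} g + \frac{3 \gamma (1 + 2 \gamma)}{r^{2}}.
\endaligned
\end{equation}

\begin{lemma}\label{l3.2}
For every $n \geq 1$ and $r > 0$, we have $0 < \gamma < n$, $0 < y < 1 - g$, and
\begin{equation}\label{3.6}
P_{0} \geq \frac{2}{r^{2}}, \qquad P_{+} \geq \frac{1}{4}, \qquad P_{-} \geq \frac{1}{8}.
\end{equation}
\end{lemma}
\begin{proof}[Proof of Lemma \ref{l3.2}]
By Definition \ref{d1}, $\gamma > 0$, $\gamma(0) = n$, and $\gamma(\infty) = 0$. Equation \eqref{1.3} is equivalent to
\begin{equation}\label{3.7}
y = 1 - g - \frac{n^{2} - \gamma^{2}}{r^{2}}.
\end{equation}
Let $Z = 2 \gamma (1 + \gamma) - r^{2} y$. Differentiating, and using $r g' = 2 \gamma g$ and $\gamma' = -r y$,
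\begin{equation}\label{3.8}
\aligned
r y' &= 2 \big[ 1 - G - (1 + \gamma) y \big], \\
r G' &= g Z, \\
r Z' &= 2 r^{2} \big[ G - 1 - (1 + \gamma) y \big].
\endaligned
\end{equation}
In particular $y(0) = \frac{1}{n + 1}$, and $(r^{2} g y)' = 2 \mu (1 - G)$.\medskip

\noindent \emph{Step 1: $y > 0$.} Suppose $r_{0}$ is the first zero of $y$. Then $y'(r_{0}) \leq 0$, so $G(r_{0}) \geq 1$. Also $Z(r_{0}) > 0$, so $G'(r_{0}) > 0$. Let $(r_{0}, r_{1})$ be the largest interval to the right of $r_{0}$ on which $G > 1$. There $r^{2} g y$ decreases, so $y < 0$, $Z > 0$, and $G$ increases. Hence $r_{1} = \infty$. But then $\gamma$ increases on $(r_{0}, \infty)$, which contradicts $\gamma(\infty) = 0$. Thus $y > 0$. It follows that $\gamma < n$, and then $y < 1 - g$ by \eqref{3.7}.\medskip

\noindent \emph{Step 2: $Z > 0$ wherever $G \leq 1$.} Suppose $G(r_{0}) \leq 1$ and $Z(r_{0}) \leq 0$. By \eqref{3.8} and Step 1, $Z$ strictly decreases as long as $G \leq 1$, and $G$ strictly decreases as long as $Z < 0$. Both therefore decrease strictly on all of $(r_{0}, \infty)$. This is impossible, because $G \geq g \to 1$.\medskip

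\noindent \emph{Step 3: the bound on $P_{0}$.} It is enough to show that $Y = (3 + 2 \gamma) y + G - 1$ is positive. We have $Y(0) = \frac{n + 2}{n + 1}$. At a first zero of $Y$ we would have $G < 1$, hence $G' > 0$ and $r^{2} y < 2 \gamma (1 + \gamma)$ by Step 2. At that point $r y' = (4 + 2 \gamma) y$, so
\[
r Y' = -2 r^{2} y^{2} + (3 + 2 \gamma) r y' + r G' > y \big[ (3 + 2 \gamma)(4 + 2 \gamma) - 4 \gamma (1 + \gamma) \big] > 0.
\]
This cannot happen at a first zero.\medskip

\noindent \emph{Step 4: the bounds on $P_{\pm}$.} If $G > 1$, then $y < 1 - g < \gamma g$, and therefore
\[
\Big( \frac{3}{2} - \gamma \Big) y = \frac{1}{2} y + (1 - \gamma) y \leq \frac{1}{2} \gamma g + \frac{1}{4} g.
\]
Hence $P_{+} \geq 1 + \frac{1}{4} g$ and $P_{-} \geq 1 - \frac{7}{8} g \geq \frac{1}{8}$.

If $G \leq 1$, then $\frac{3}{2} y < 3 \gamma (1 + \gamma) / r^{2}$ by Step 2, so $P_{-} \geq 1 + \frac{1}{2} g - \frac{9}{8} g \geq \frac{3}{8}$. When $\gamma \geq 1$, we have $P_{+} \geq 1 - \frac{1}{2} y \geq \frac{1}{2}$. When $\gamma < 1$, \eqref{3.7} and Step 2 give
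\[
1 \geq y + \frac{1 - \gamma^{2}}{r^{2}} \geq y + \frac{1 - \gamma}{2 \gamma} y = \frac{1 + \gamma}{2 \gamma} y.
\]
Thus $(\frac{3}{2} - \gamma) y \leq \frac{\gamma (3 - 2 \gamma)}{1 + \gamma} \leq \frac{3}{4}$, where the last inequality is $8 \gamma^{2} - 9 \gamma + 3 \geq 0$. So $P_{+} \geq \frac{1}{4}$.
\end{proof}

By \eqref{1.4} and Lemma \ref{l3.2}, the functions $\gamma$, $G$, and $r^{2} y = -r \gamma'$ are bounded.

We turn to the identity. If $i \partial_{t} \xi + L \xi = U \xi$ with $U$ real, then
\begin{equation}\label{3.9}
\partial_{t} \Im(\bar{\xi} \xi') = -2 (|\xi'|^{2})' - 2 k |\xi'|^{2} + \frac{1}{2} (L |\xi|^{2})' - U' |\xi|^{2}.
\end{equation}
Write
\[
\rho = |z|^{2}, \quad p = |z'|^{2}, \quad q = |z''|^{2}, \quad j = \Im(\bar{z} z'), \quad J = \Im(\bar{z}' z''), \quad A = r \mu.
\]
By \eqref{2.7}, $\partial_{t} z = i (L z - W z) - i F$. We leave out the term $-iF$ until the end of the proof. Then
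\[
i \partial_{t} z' + L z' = (W - k') z' + W' z, \qquad \partial_{t} W = -2 g (j' + k j).
\]
Apply \eqref{3.9} to $z'$ and to $z$. The source $W' z$ contributes $W' \Re(\bar{z} z'') - \frac{1}{2} W'' \rho' - W' p$ to $\partial_{t} J$, and
\begin{equation}\label{3.10}
\Re(\bar{z} z'') = \frac{1}{2} \rho'' - p.
\end{equation}
Therefore, in the sense of distributions on $(0, \infty)$,
\begin{align}
\partial_{t} J &= -2 q' - 2 k q + \frac{1}{2} (L p)' + k'' p - 3 W' p + \frac{1}{2} (W' \rho'' - W'' \rho'), \label{3.11} \\
\partial_{t} (W j) &= -g \big[ (j^{2})' + 2 k j^{2} \big] + W \Big[ -2 p' - 2 k p + \frac{1}{2} (L \rho)' - \rho W' \Big]. \label{3.12}
\end{align}

Multiply \eqref{3.11} by $A$ and \eqref{3.12} by $\frac{3}{2} A$, and add. We use the symbol $\equiv$ between two expressions whose difference has the form
\begin{equation}\label{3.13}
\sum_{l = 1}^{3} \partial_{r}^{l} (r^{l + 1} \Phi_{l}), \qquad |\Phi_{l}| \lesssim S := Q + g p + \frac{W^{2}}{r^{2}}.
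\end{equation}
Every derivative discarded below is of this form. To see this, use that $\gamma$, $r \gamma'$, $g \rho$, and $W$ are bounded, and that $|W'| \lesssim |W| / r + f |z'|$.

Since $A' - k A = \mu$ and $A g = \mu^{2}$,
\begin{equation}\label{3.14}
-2 A (q' + k q) \equiv 2 \mu q, \qquad -\frac{3}{2} A g \big[ (j^{2})' + 2 k j^{2} \big] = -\frac{3}{2} (\mu^{2} j^{2})' \equiv 0,
\end{equation}
and
\begin{equation}\label{3.15}
-3 A W' p - 3 A W (p' + k p) \equiv 3 \mu W p.
\end{equation}
By \eqref{3.8}, $\gamma'' = (1 + 2 \gamma) y + 2 (G - 1)$, that is, $L \gamma = 2 (G - 1)$. Since $A' = 2 (1 + \gamma) \mu$,
\begin{equation}\label{3.16}
\frac{1}{2} A (L p)' \equiv -(1 + \gamma) (\mu p')' \equiv -\mu (L \gamma) p = -2 \mu (G - 1) p.
\end{equation}
Also $r k'' = 2 \gamma'' + 4 y + 2 (1 + 2 \gamma) / r^{2}$, so that
\begin{equation}\label{3.17}
\frac{1}{2} A (L p)' + A k'' p \equiv \mu P_{0} p.
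\end{equation}
Next, since $g \rho = g + W$ and $(r^{2} g)' = 2 r G$,
\begin{equation}\label{3.18}
-\frac{3}{2} A \rho W W' = -\frac{3}{2} r^{2} (g + W) W W' \equiv \frac{3}{2} r G W^{2} + r W^{3}.
\end{equation}

Two terms remain, and both are quadratic in $W$. From $\rho = 1 + W / g$,
\begin{equation}\label{3.19}
g \rho' = W' - \frac{2 \gamma}{r} W, \qquad g L \rho = W'' + \frac{1 - 2 \gamma}{r} W' + 2 y W.
\end{equation}
Hence
\begin{equation}\label{3.20}
\aligned
\frac{1}{2} A (W' \rho'' - W'' \rho') &= -2 r \gamma (W')^{2} + (\gamma + 2 \gamma^{2} + r^{2} y) W W' + r \gamma W W'' \\
&\equiv -3 r \gamma (W')^{2} + 2 (\gamma^{2} + r^{2} y) W W',
\endaligned
\end{equation}
and
\begin{equation}\label{3.21}
\aligned
\frac{3}{4} A W (L \rho)' &\equiv -\frac{3}{4} \big( r^{2} W' + 2 (1 + \gamma) r W \big) \Big( W'' + \frac{1 - 2 \gamma}{r} W' + 2 y W \Big) \\
&\equiv \frac{3}{2} (1 + 2 \gamma) r (W')^{2} + 3 (\gamma + \gamma^{2} - r^{2} y) W W' - 3 (1 + \gamma) r y W^{2}.
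\endaligned
\end{equation}
By \eqref{3.8}, $(3 \gamma + 5 \gamma^{2} - r^{2} y)' = -r [(3 + 8 \gamma) y + 2 (1 - G)]$. Therefore,
\begin{equation}\label{3.22}
\eqref{3.20} + \eqref{3.21} \equiv \frac{3}{2} r (W')^{2} + r \Big[ 1 - G + \Big( \gamma - \frac{3}{2} \Big) y \Big] W^{2}.
\end{equation}
Adding \eqref{3.14}, \eqref{3.15}, \eqref{3.17}, \eqref{3.18}, and \eqref{3.22},
\begin{equation}\label{3.23}
\partial_{t} \Big[ A \Big( J + \frac{3}{2} W j \Big) \Big] \equiv r \Big[ 2 g q + g P_{0} p + 3 g W p + \frac{3}{2} (W')^{2} + P_{+} W^{2} + W^{3} \Big].
\end{equation}

The terms $3 g W p$ and $W^{3}$ are negative where the density is below that of the vortex. We complete a square there. Let $W_{+} = \max(W, 0)$ and $W_{-} = \min(W, 0)$. By \eqref{3.10} and \eqref{3.19},
\begin{equation}\label{3.24}
\aligned
3 \mu W_{-} p &\equiv -3 \mu W_{-} \Re(\bar{z} z'') - \frac{3}{2} r \Big( W_{-}' + \frac{1 + 2 \gamma}{r} W_{-} \Big) \Big( W_{-}' - \frac{2 \gamma}{r} W_{-} \Big) \\
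&\equiv -3 \mu W_{-} \Re(\bar{z} z'') - \frac{3}{2} r (W_{-}')^{2} + \frac{3 \gamma (1 + 2 \gamma)}{r} W_{-}^{2}.
\endaligned
\end{equation}
Furthermore,
\[
2 g q - 3 g W_{-} \Re(\bar{z} z'') = 2 g \Big| z'' - \frac{3}{4} W_{-} z \Big|^{2} - \frac{9}{8} (g + W_{-}) W_{-}^{2}.
\]
Thus \eqref{3.23} becomes $\partial_{t} [A (J + \frac{3}{2} W j)] \equiv r \mathcal D$, where
\begin{equation}\label{3.25}
\aligned
\mathcal D = {} & 2 g \Big| z'' - \frac{3}{4} W_{-} z \Big|^{2} + g (P_{0} + 3 W_{+}) |z'|^{2} + \frac{3}{2} (W_{+}')^{2} \\
& + P_{+} W_{+}^{2} + P_{-} W_{-}^{2} + W_{+}^{3} + \frac{1}{8} |W_{-}|^{3}.
\endaligned
\end{equation}
By Lemma \ref{l3.2}, every term is nonnegative. Since $g |z|^{2} \leq 1$ wherever $W < 0$, \eqref{3.6} also gives $\mathcal D \gtrsim Q$.

Integrate this identity against $\kappa = \chi_{R} (1 - \chi_{\tau})$, where $0 < \tau < \frac{1}{2}$. The terms \eqref{3.13} contribute
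\[
O \Big( \int_{\tau}^{2 \tau} S \, r dr + \int_{R}^{2R} S \, r dr \Big).
\]
By \eqref{2.4} and \eqref{2.8}, $r S$ is integrable near the origin, so the first integral vanishes as $\tau \to 0$. For $r \geq 1$, $S \lesssim Q + g |z'|^{2}$.

Finally, restore the term $\zeta = -iF$ in $\partial_{t} z$. After one integration by parts, its contribution is
\[
\aligned
&\int \big[ 2 \kappa A \Im(\bar{\zeta}' z'') - (\kappa A)' \Im(\bar{z}' \zeta') \big] dr \\
&\qquad + \frac{3}{2} \int \kappa A \big[ 2 g \Re(\bar{z} \zeta) j + W \Im(\bar{\zeta} z' + \bar{z} \zeta') \big] dr.
\endaligned
\]
In the limit $\tau \to 0$, this is bounded by a constant times
\[
\int \chi_{R} \big( Q^{1/2} \, r f |F'| + r g |F| |z'| \big) r dr + \int_{R}^{2R} |z'| |F'| \mu dr.
\]
The Cauchy--Schwarz inequality now gives \eqref{3.3}.
\end{proof}

\section{Energy far from the vortex}
Far from the origin $|w|$ is close to $1$, whatever the size of the energy. We use this to bound the energy there, with a growing weight, by the energy in a fixed disc. For $R \geq 1$ let
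\begin{equation}\label{4.1}
\omega_{R}(r) = (1 + r) \Big( 1 + \frac{r}{R} \Big)^{-5/2}.
\end{equation}

\begin{theorem}\label{t4.1}
There exists $R_{0} = R_{0}(n, E_{0}) \geq 1$ such that for every $R \geq R_{0}$ and all $t_{1} < t_{2}$,
\begin{equation}\label{4.2}
\int_{t_{1}}^{t_{2}} \int_{0}^{\infty} \omega_{R} e \, r dr dt \lesssim R^{2} E[u] + \int_{t_{1}}^{t_{2}} \int_{0}^{2 R_{0}} e \, r dr dt.
\end{equation}
The implicit constant does not depend on $R$, $t_{1}$, or $t_{2}$.
\end{theorem}
\begin{proof}
Let $\alpha(r) = \int_{0}^{r} s (1 + s / R)^{-5/2} ds$, and write $x = r / R$. Then $\alpha \sim r^{2} (1 + x)^{-2}$, and $|r^{l} \alpha^{(l)}| \lesssim \alpha$ for $l \leq 3$. Moreover,
\begin{equation}\label{4.3}
r \alpha' \leq 2 \alpha, \qquad \alpha \lesssim (1 + x)^{1/2} r \alpha', \qquad r^{3} \alpha''' \leq \frac{5}{2} \alpha.
\end{equation}
The first inequality holds because $\alpha' / r$ decreases, and the second is immediate. For the third,
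\[
r^{3} \alpha''' = R^{2} \frac{x^{3} (\frac{15}{4} x - 5)}{(1 + x)^{9/2}}, \qquad \alpha \geq R^{2} \int_{0}^{x} \frac{s \, ds}{(1 + s)^{3}} = \frac{R^{2} x^{2}}{2 (1 + x)^{2}},
\]
so $r^{3} \alpha''' / \alpha \leq \frac{15}{2} x^{2} (1 + x)^{-5/2} \leq 120 \cdot 5^{-5/2} < \frac{5}{2}$.

By Lemma \ref{l2.1}, $\eta = |w|^{2} - 1$ satisfies $|\eta| \lesssim r^{-1/2}$ for $r \geq 1$. Take $R_{0}$ so large that $|\eta| \leq \frac{1}{4}$ for $r \geq R_{0}$. In that region write $w = \sigma e^{i \varphi}$ with $\sigma > 0$, and let $v = \varphi'$. Then $e \sim v^{2} + (\sigma')^{2} + V^{2}$, and \eqref{2.2} becomes
\begin{equation}\label{4.4}
\partial_{t} \eta = -\frac{2}{\mu} (\mu \sigma^{2} v)', \qquad \partial_{t} v = \Big( \frac{L \sigma}{\sigma} - v^{2} - V \Big)'.
\end{equation}
We also need the excess mass in a disc,
\begin{equation}\label{4.5}
m(t, r) = \int_{0}^{r} V(t, s) \, s ds, \qquad \nu = \frac{m}{r^{2}}.
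\end{equation}
It satisfies $\partial_{t} m = -2 \mu \sigma^{2} v$ for $r \geq R_{0}$. By the Cauchy--Schwarz and Hardy inequalities,
\begin{equation}\label{4.6}
m^{2} \leq r^{2} \int_{0}^{r} e \, s ds, \qquad \int \nu^{2} r dr \leq \int V^{2} r dr.
\end{equation}
For a small absolute constant $\delta > 0$, define
\begin{equation}\label{4.7}
\aligned
a &= (1 - \chi_{R_{0}}) \alpha, \qquad b = \frac{1}{2} \Big( \frac{a}{r} - (1 - \delta) a' \Big), \\
M(t) &= \int (r a \, \eta v - b \, m v) dr.
\endaligned
\end{equation}
The first term in $M$ is a localized momentum, as in \cite{BGS}. We have $|r^{l} a^{(l)}| \lesssim \alpha$ for $l \leq 3$ and $|r^{l + 1} b^{(l)}| \lesssim \alpha$ for $l \leq 2$. By \eqref{4.6},
\begin{equation}\label{4.8}
|M(t)| \lesssim R^{2} E[u].
\end{equation}

We differentiate $M$ as if $w$ were smooth. To justify this, run the argument with the function $z$ of \eqref{2.6} in place of $w$. The boundary terms at infinity are integrable functions of $r$, so they vanish along a sequence. The forcing adds $O(R^{2} \| F \|_{\mathcal H})$ to $dM/dt$. We then obtain \eqref{4.2} on letting $\epsilon \to 0$.

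Let $\mathcal E$ denote any quantity that satisfies
\begin{equation}\label{4.9}
|\mathcal E| \lesssim \int_{R_{0}}^{\infty} \alpha r^{-1/2} (e + \nu^{2}) dr,
\end{equation}
with a constant independent of $R_{0}$ and $R$. By \eqref{4.4},
\[
\aligned
\partial_{t} (\eta v) = {} & -\Big[ (2 \sigma^{2} - 1) v^{2} + (2 + \sigma^{-2}) (\sigma')^{2} + \frac{1}{2} g \eta^{2} - \frac{k \eta \sigma'}{\sigma} \Big]' \\
& + \Big( \frac{\eta \sigma'}{\sigma} \Big)'' - 2 k \big( \sigma^{2} v^{2} + (\sigma')^{2} \big) - \frac{1}{2} g' \eta^{2}.
\endaligned
\]
Here $\sigma^{2} = 1 + O(r^{-1/2})$, while $1 - g$, $r g'$, and $r k - 1$ are $O(r^{-2})$ by \eqref{1.4}. Integrating by parts,
\begin{equation}\label{4.10}
\frac{d}{dt} \int r a \, \eta v \, dr = \int \Big[ (r a' - a) v^{2} + (3 r a' + a) (\sigma')^{2} + \frac{r a' + a}{2} V^{2} \Big] dr + \mathcal E.
\end{equation}
Next, since $\sigma'' / \sigma = (\sigma' / \sigma)' + (\sigma' / \sigma)^{2}$,
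\[
\aligned
\frac{d}{dt} \int b m v \, dr = {} & \int \Big[ -2 b \mu \sigma^{2} v^{2} + (b m)' V + (b m)'' \frac{\sigma'}{\sigma} \Big] dr \\
& + \int (b m)' \Big[ v^{2} - \frac{(\sigma')^{2}}{\sigma^{2}} - \frac{k \sigma'}{\sigma} \Big] dr.
\endaligned
\]
We have
\[
\aligned
(b m)' &= r b V + b' m = O \big( \alpha (|V| + |\nu|) \big), \\
(b m)'' &= 2 r b g \sigma \sigma' + O \Big( \frac{\alpha}{r} (|V| + |\nu|) \Big).
\endaligned
\]
Also $|V| + |\nu| \lesssim r^{-1/2}$, and $m V = (m^{2})' / (2r)$. Therefore,
\begin{equation}\label{4.11}
\frac{d}{dt} \int b m v \, dr = \int \Big[ r b \big( -2 v^{2} + 2 (\sigma')^{2} + V^{2} \big) - \frac{1}{2} \Big( \frac{b'}{r} \Big)' m^{2} \Big] dr + \mathcal E.
\end{equation}
Subtracting \eqref{4.11} from \eqref{4.10},
\begin{equation}\label{4.12}
\frac{dM}{dt} = \int \Big\{ r a' \Big[ \delta v^{2} + (4 - \delta) (\sigma')^{2} + \Big( 1 - \frac{\delta}{2} \Big) V^{2} \Big] + \frac{1}{2} \Big( \frac{b'}{r} \Big)' m^{2} \Big\} dr + \mathcal E.
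\end{equation}
By \eqref{4.7},
\[
\frac{1}{2} \Big( \frac{b'}{r} \Big)' m^{2} = \frac{1}{4} \Big[ 3 a - 3 r a' + 2 r^{2} a'' - r^{3} a''' + \delta r^{4} \Big( \frac{a''}{r} \Big)' \Big] \nu^{2},
\]
and one more integration by parts gives
\[
\int r a' V^{2} dr = \int \Big[ r a' \Big( V - \frac{\nu}{2} \Big)^{2} + \frac{1}{4} (3 r a' - 2 r^{2} a'') \nu^{2} \Big] dr.
\]
Consequently,
\begin{equation}\label{4.13}
\aligned
\frac{dM}{dt} = \int \Big\{ & r a' \Big[ \delta v^{2} + (4 - \delta) (\sigma')^{2} + \Big( V - \frac{\nu}{2} \Big)^{2} - \frac{\delta}{2} V^{2} \Big] \\
& + \frac{1}{4} \Big[ 3 a - r^{3} a''' + \delta r^{4} \Big( \frac{a''}{r} \Big)' \Big] \nu^{2} \Big\} dr + \mathcal E.
\endaligned
\end{equation}

For $r \geq 2 R_{0}$ we have $a = \alpha$. There \eqref{4.3} gives
\[
3 a - r^{3} a''' \geq \frac{\alpha}{2}, \qquad r \alpha' V^{2} \leq 2 r \alpha' \Big( V - \frac{\nu}{2} \Big)^{2} + \alpha \nu^{2}.
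\]
Fix $\delta$ so small that the integrand in \eqref{4.13} is $\gtrsim r \alpha' e + \alpha \nu^{2}$ in this region. Again by \eqref{4.3}, for $r, R \geq R_{0}$,
\[
\alpha r^{-1/2} \lesssim \Big( \frac{1}{r} + \frac{1}{R} \Big)^{1/2} r \alpha' \lesssim R_{0}^{-1/2} r \alpha'.
\]
Hence the part of \eqref{4.9} with $r \geq 2 R_{0}$ is absorbed once $R_{0} = R_{0}(n, E_{0})$ is large. Fix such an $R_{0}$. By \eqref{4.6} and $\alpha \leq r^{2}$, the region $R_{0} \leq r \leq 2 R_{0}$ contributes $O(\int_{0}^{2 R_{0}} e \, r dr)$, uniformly in $R$. Since $\alpha' \sim \omega_{R}$ for $r \geq 1$,
\begin{equation}\label{4.14}
\frac{dM}{dt} \geq c \int_{0}^{\infty} \omega_{R} e \, r dr - C \int_{0}^{2 R_{0}} e \, r dr.
\end{equation}
Integrating in time and using \eqref{4.8} proves \eqref{4.2}.
\end{proof}

\section{Local energy decay}
Theorems \ref{t3.1} and \ref{t4.1} can now be combined. The weight $\omega_{R}$ has size $R$ where the virial is truncated, which makes the truncation error small.

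\begin{proof}[Proof of Theorem \ref{t1.2}]
Let $0 < \epsilon < 1$ be small enough that $R = \epsilon^{-2} \geq 2 R_{0}$. For $T > 0$ let
\begin{equation}\label{5.1}
X = \int_{-T - 1}^{T + 1} \int_{0}^{\infty} \omega_{R} e \, r dr dt,
\end{equation}
which is finite because $\omega_{R}$ is bounded. With $z$ and $F$ as in \eqref{2.6}, decompose $w = z + h$. Then
\begin{equation}\label{5.2}
i \partial_{t} h + L h = K, \qquad K = N(w) - \phi_{\epsilon} \ast N(w).
\end{equation}
All error terms will be estimated by
\begin{equation}\label{5.3}
e^{\ast}(t, r) = e(t, r) + \frac{1}{\epsilon} \int_{-\epsilon}^{\epsilon} \Big[ e(t + s, r) + \frac{1}{\epsilon} |u(t + s, r) - u(t, r)|^{2} \Big] ds.
\end{equation}
Apply \eqref{2.9} with $\omega = 1$ and with $\omega = \omega_{R}$. Since $\omega_{R} \sim 1 + r$ for $r \leq 2R$,
\begin{equation}\label{5.4}
\sup_{t} \int e^{\ast} r dr \lesssim E[u], \qquad \int_{-T}^{T} \int_{0}^{2R} (1 + r) e^{\ast} r dr dt \lesssim X.
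\end{equation}

\begin{lemma}\label{l5.1}
The following bounds hold almost everywhere:
\begin{gather}
g (|h|^{2} + |K|^{2} + |F|^{2}) + |V - W|^{2} \lesssim \epsilon e^{\ast}, \label{5.5} \\
g (|z'|^{2} + |h'|^{2}) + W^{2} \lesssim e^{\ast}, \qquad g |L z|^{2} \lesssim \epsilon^{-1} e^{\ast}, \label{5.6} \\
r^{2} g |F'|^{2} \lesssim \epsilon^{1/2} (1 + r) e^{\ast}. \label{5.7}
\end{gather}
\end{lemma}
\begin{proof}[Proof of Lemma \ref{l5.1}]
Write $u_{s} = u(t - s)$, $w_{s} = w(t - s)$, and $\tilde{u} = f z = \int \phi_{\epsilon}(s) u_{s} ds$. The functions $u_{s}$ and $\tilde{u}$ are bounded, and $|u|^{2}$ and $(|u|^{2} - g) u$ are Lipschitz functions of $u$ on bounded sets. Hence
\[
f (|h| + |K| + |F|) + |V - W| \lesssim \frac{1}{\epsilon} \int_{-\epsilon}^{\epsilon} |u_{s} - u| ds \lesssim (\epsilon e^{\ast})^{1/2},
\]
which is \eqref{5.5}. The first bound in \eqref{5.6} follows from this and from $z' = \phi_{\epsilon} \ast w'$. Since $\partial_{t} \phi_{\epsilon}$ has mean zero,
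\[
f |\partial_{t} z| \lesssim \frac{1}{\epsilon^{2}} \int_{-\epsilon}^{\epsilon} |u_{s} - u| ds \lesssim (e^{\ast} / \epsilon)^{1/2}.
\]
Together with \eqref{2.7} and $f |N(w)| \lesssim |V|$, this gives the second bound in \eqref{5.6}.

For \eqref{5.7} we use the cancellation in the commutator $F$, in the manner of \cite{CET}. By \eqref{2.3},
\[
F' = \frac{2 \gamma}{r} F + \int \phi_{\epsilon}(s) \big[ 2 (|u_{s}|^{2} - |\tilde{u}|^{2}) w_{s}' + (u_{s}^{2} - \tilde{u}^{2}) \bar{w}_{s}' \big] ds.
\]
By \eqref{2.10}, $|u_{s} - \tilde{u}|^{2} \lesssim \epsilon^{1/2} / r$ for $|s| \leq \epsilon$. Therefore $r^{2} g |F'|^{2} \lesssim g |F|^{2} + \epsilon^{1/2} r e^{\ast}$.
\end{proof}

We first estimate $z$. Since $\Im(\bar{z}' z'') = \Im(\bar{z}' L z)$, \eqref{5.4} and \eqref{5.6} give $|I_{R}| \lesssim R \epsilon^{-1/2} E[u]$. For $r \geq 1$, $z'' = L z - k z'$ and \eqref{5.6} give $Q + g |z'|^{2} \lesssim \epsilon^{-1} e^{\ast}$. By Lemma \ref{l5.1},
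\[
g (r^{2} |F'|^{2} + r |F| |z'|) \lesssim \epsilon^{1/2} (1 + r) e^{\ast}.
\]
Integrating \eqref{3.3} over $[-T, T]$ and using \eqref{5.4},
\begin{equation}\label{5.8}
\int_{-T}^{T} \int_{0}^{R} Q \, r dr dt \lesssim R \epsilon^{-1/2} E[u] + \Big( \epsilon^{1/2} + \frac{1}{\epsilon R} \Big) X.
\end{equation}

For $h$ the ordinary virial suffices. Apply \eqref{3.9} to \eqref{5.2}, multiply by $\chi_{R} r \mu$, and integrate by parts as in \eqref{3.14} and \eqref{3.16}. This gives
\begin{equation}\label{5.9}
\aligned
\frac{d}{dt} \int \chi_{R} \Im(\bar{h} h') r \mu \, dr = {} & 2 \int \chi_{R} \big[ |h'|^{2} - (G - 1) |h|^{2} \big] \mu dr \\
& + O \Big( \int_{R}^{2R} (|h'|^{2} + |h|^{2}) \mu dr \Big) \\
& + O \Big( \int_{0}^{2R} |K| (r |h'| + |h|) \mu dr \Big).
\endaligned
\end{equation}
Since $h, K \in C(\mathbb{R}; \mathcal H)$, this computation is justified by a second mollification in time. By \eqref{2.5}, there is no contribution from the origin. By \eqref{5.4}--\eqref{5.6},
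\begin{equation}\label{5.10}
\int_{-T}^{T} \int_{0}^{R} |h'|^{2} \mu dr dt \lesssim R E[u] + \Big( \epsilon^{1/2} + \frac{1}{R} \Big) X.
\end{equation}

For $r \leq 2 R_{0}$, \eqref{5.5} implies $e \lesssim R_{0}^{2} Q + g |h'|^{2} + \epsilon e^{\ast}$. Recall that $R_{0}$ depends only on $n$ and $E_{0}$, and that $R = \epsilon^{-2}$. Then \eqref{5.8} and \eqref{5.10} yield
\begin{equation}\label{5.11}
\int_{-T - 1}^{T + 1} \int_{0}^{2 R_{0}} e \, r dr dt \lesssim R^{2} E[u] + \epsilon^{1/2} X,
\end{equation}
where the two extra unit intervals of time contribute at most $2 E[u]$. Inserting \eqref{5.11} into Theorem \ref{t4.1},
\begin{equation}\label{5.12}
X \leq C \epsilon^{-4} E[u] + C \epsilon^{1/2} X,
\end{equation}
with $C = C(n, E_{0})$. Fix $\epsilon = \epsilon(n, E_{0})$ with $C \epsilon^{1/2} \leq \frac{1}{2}$, and let $T \to \infty$. We obtain
\begin{equation}\label{5.13}
\int_{\mathbb{R}} \int_{0}^{2 R_{0}} e \, r dr dt \lesssim E[u].
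\end{equation}

Now apply Theorem \ref{t4.1} again, with an arbitrary $R \geq R_{0}$. Since $\omega_{R} \sim R$ on $[R, 2R]$, \eqref{5.13} gives
\[
\int_{\mathbb{R}} \int_{R}^{2R} e \, r dr dt \lesssim R E[u].
\]
Summing over dyadic annuli proves \eqref{1.6}.
\end{proof}

\section{The Liouville theorem and convergence to the vortex}
The two remaining theorems are consequences of \eqref{1.6}.

\begin{proof}[Proof of Theorem \ref{t1.3}]
Suppose $E[u] > 0$. By \eqref{1.7} and conservation of energy, there is an $R \geq 1$ such that $\int_{0}^{R} e(t) \, r dr \geq \frac{1}{2} E[u]$ for all $t \geq 0$. This contradicts \eqref{1.6}. Hence $E[u] = 0$, so $w(t)$ is a constant of modulus one, and by \eqref{2.2} this constant does not depend on $t$.

If $u$ is periodic up to a phase, then $t \mapsto e(t)$ is a continuous, periodic curve in $L^{1}(r dr)$. Its image is compact, so \eqref{1.7} holds.
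\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
Fix $\beta \in C_{0}^{\infty}(1, 2)$ with $\beta \geq 0$ and $\int \beta \mu dr = 1$, and let $\lambda(t) = \int w(t) \beta \mu dr$. By \eqref{2.2}, $\lambda \in C^{1}(\mathbb{R})$ and
\begin{equation}\label{6.1}
\frac{d \lambda}{dt} = -i \int (w' \beta' + V w \beta) \mu dr.
\end{equation}
Let $R \geq 2$. Then $\sup_{1 \leq r \leq R} |w - \lambda|^{2} \leq C_{R} \int_{0}^{R} e \, r dr$. For $1 \leq r \leq 2$,
\[
\big| |\lambda| - 1 \big| \lesssim |w(r) - \lambda| + |V(r)|.
\]
Combining these bounds with \eqref{6.1}, and with \eqref{2.4} applied to $w - \lambda$,
\begin{equation}\label{6.2}
\| \psi - \lambda \Psi_{n} \|_{H^{1}(B_{R})}^{2} + (|\lambda| - 1)^{2} + \Big| \frac{d \lambda}{dt} \Big|^{2} \leq C_{R} \int_{0}^{R} e \, r dr.
\end{equation}
The right side is bounded in $t$, and it is integrable in $t$ by Theorem \ref{t1.2}.

By Lemma \ref{l2.2}, the functions $\| \psi - \lambda \Psi_{n} \|_{L^{2}(B_{R})}^{2}$ and $(|\lambda| - 1)^{2}$ are uniformly continuous in $t$. Being integrable, they tend to zero as $t \to \pm \infty$. We can therefore choose $\vartheta \in C^{1}(\mathbb{R})$ with $\lambda = |\lambda| e^{i \vartheta}$ for all large $|t|$. Then \eqref{6.2} gives $\frac{d \vartheta}{dt} \in L^{2}(\mathbb{R})$ and \eqref{1.8}.

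Furthermore, $e^{-i \vartheta} \psi$ converges to $\Psi_{n}$ in $L^{2}(B_{R})$ and is bounded in $H^{1}(B_{R})$, so it converges weakly in $H^{1}(B_{R})$. For equivariant functions, this implies uniform convergence on compact subsets of $\mathbb{R}^{2} \setminus \{ 0 \}$.

Finally, let $2 < p < \infty$. Since $V$ is bounded, $V(t) \to 0$ in $L^{p}(B_{R})$ for every $R$. By Lemma \ref{l2.1},
\[
\sup_{t} \int_{R}^{\infty} |V|^{p} r dr \lesssim_{p} R^{-(p - 2)/2} E[u].
\]
Letting $R \to \infty$ proves \eqref{1.9}.
\end{proof}

\begin{thebibliography}{KMMV21}

\bibitem[BGS15]{BGS} F. B{\'e}thuel, P. Gravejat, and D. Smets, \emph{Asymptotic stability in the energy space for dark solitons of the Gross--Pitaevskii equation}, Ann. Sci. {\'E}c. Norm. Sup{\'e}r. 48 (2015).

\bibitem[BS99]{BSa} F. B{\'e}thuel and J.-C. Saut, \emph{Travelling waves for the Gross--Pitaevskii equation I}, Ann. Inst. H. Poincar{\'e} Phys. Th{\'e}or. 70 (1999).

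\bibitem[BS07]{BSm} F. B{\'e}thuel and D. Smets, \emph{A remark on the Cauchy problem for the 2D Gross--Pitaevskii equation with nonzero degree at infinity}, Differential Integral Equations 20 (2007).

\bibitem[CEQ94]{CEQ} X. Chen, C. M. Elliott, and T. Qi, \emph{Shooting method for vortex solutions of a complex-valued Ginzburg--Landau equation}, Proc. Roy. Soc. Edinburgh Sect. A 124 (1994).

\bibitem[CGP25]{CGP} C. Collot, P. Germain, and E. Pacherie, \emph{Estimates for the Gross--Pitaevskii equation linearized around a vortex}, arXiv:2503.02953.

\bibitem[CET94]{CET} P. Constantin, W. E, and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).

\bibitem[Dod23]{Dod} B. Dodson, \emph{A Liouville theorem for the Chern--Simons--Schr{\"o}dinger equation}, arXiv:2302.12384.

\bibitem[GPS22]{GPS} P. Gravejat, E. Pacherie, and D. Smets, \emph{On the stability of the Ginzburg--Landau vortex}, Proc. Lond. Math. Soc. 125 (2022); arXiv:2106.02511.

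\bibitem[GS15]{GS} P. Gravejat and D. Smets, \emph{Asymptotic stability of the black soliton for the Gross--Pitaevskii equation}, Proc. Lond. Math. Soc. 111 (2015).

\bibitem[Gro61]{Gro} E. P. Gross, \emph{Structure of a quantized vortex in boson systems}, Nuovo Cimento 20 (1961).

\bibitem[GHN18]{GHN} Z. Guo, Z. Hani, and K. Nakanishi, \emph{Scattering for the 3D Gross--Pitaevskii equation}, Comm. Math. Phys. 359 (2018).

\bibitem[HH94]{HH} R.-M. Herv{\'e} and M. Herv{\'e}, \emph{{\'E}tude qualitative des solutions r{\'e}elles d'une {\'e}quation diff{\'e}rentielle li{\'e}e {\`a} l'{\'e}quation de Ginzburg--Landau}, Ann. Inst. H. Poincar{\'e} Anal. Non Lin{\'e}aire 11 (1994).

\bibitem[HM26]{HM} J. Holmer and N. Malik, \emph{Direct virial estimates and asymptotic stability of gray solitons}, arXiv:2611.40174.

\bibitem[KMMV21]{KMMV} M. Kowalczyk, Y. Martel, C. Mu{\~n}oz, and H. Van Den Bosch, \emph{A sufficient condition for asymptotic stability of kinks in general $(1+1)$-scalar field models}, Ann. PDE 7 (2021).

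\bibitem[KM26]{KM} C. Kwak and C. Mu{\~n}oz, \emph{Local energy decay for small radial solutions of the two-dimensional Hamiltonian $abcd$ Boussinesq system}, arXiv:2611.23995.

\bibitem[LM99]{LM} L. Lassoued and P. Mironescu, \emph{Ginzburg--Landau type energy with discontinuous constraint}, J. Anal. Math. 77 (1999).

\bibitem[LPP$^{+}$26]{LPPSS} J. L{\"u}hrmann, J. M. Palacios, F. Pusateri, W. Schlag, and S. Shahshahani, \emph{Asymptotic stability of the degree-one vortex in the abelian Yang--Mills--Higgs model}, arXiv:2608.10610.

\bibitem[LSS25]{LSS} J. L{\"u}hrmann, W. Schlag, and S. Shahshahani, \emph{On the Gross--Pitaevskii evolution linearized around the degree-one vortex}, arXiv:2503.07345.

\bibitem[MM00]{MM} Y. Martel and F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg--de Vries equation}, J. Math. Pures Appl. 79 (2000).

\bibitem[Mor68]{Mor} C. S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A 306 (1968).

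\bibitem[OS97]{OS} Y. N. Ovchinnikov and I. M. Sigal, \emph{Ginzburg--Landau equation I. Static vortices}, CRM Proc. Lecture Notes 12, Amer. Math. Soc., 1997.

\bibitem[Pit61]{Pit} L. P. Pitaevskii, \emph{Vortex lines in an imperfect Bose gas}, Sov. Phys. JETP 13 (1961).

\bibitem[WX96]{WX} M. I. Weinstein and J. Xin, \emph{Dynamic stability of vortex solutions of Ginzburg--Landau and nonlinear Schr{\"o}dinger equations}, Comm. Math. Phys. 180 (1996).

\bibitem[ZS73]{ZS} V. E. Zakharov and A. B. Shabat, \emph{Interaction between solitons in a stable medium}, Sov. Phys. JETP 37 (1973).

\end{thebibliography}
\end{document}
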